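\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[text={6in,8.5in},centering]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem*{organization}{Organization}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\wX}{\widetilde X}
\newcommand{\wC}{\widetilde C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tor}{tor}

\title{Seifert fibered surgery on hyperbolic knots is integral or half-integral}
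\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if $p/q$-surgery on a hyperbolic knot in $S^3$ is Seifert fibered, then $|q|\leq 2$, and that a given knot has at most one such surgery with $|q|=2$. The previous general bound was $|q|\leq 8$. More generally, for a hyperbolic knot in a homology sphere, a lens space filling and a non-Haken small Seifert fibered filling lie at distance at most two. This distance bound is sharp.
\end{abstract}

\maketitle

\section{Introduction}

Seifert fibered surgeries on hyperbolic knots have been classified only for special families. Meier \cite{Meier} determined them for pretzel knots and for all but one family of Montesinos knots (see also Wu \cite{Wu12}). Ichihara and Masai \cite{IM} treated the remaining family, which finished the arborescent knots, and they also treated the alternating knots. In all of these cases the slope is an integer, as the following conjecture predicts (see \cite[Conjecture 4.8]{Gor98}).

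\begin{conjecture}\label{conj}
If $K\subset S^3$ is hyperbolic and $K(p/q)$ is Seifert fibered, then $|q|=1$.
\end{conjecture}

Here and below, $p/q\neq 1/0$ is in lowest terms. For an arbitrary hyperbolic knot, the conjecture is known when $K(p/q)$ is a lens space \cite{CGLS} or is Haken \cite{BZ94,BZ98}. The bound $|q|\leq 2$ is known when $K(p/q)$ has finite fundamental group \cite{BZ96}, and when $K$ is fibered with monodromy that veers neither right nor left (see \cite{Ni}). Issa and McCoy \cite{IMc} showed that, in many cases, a Seifert fibered space obtained by non-integral surgery is also obtained from a torus knot or a cable of one. Meier quotes an unpublished bound $|q|\leq 4$ of Baker, Gordon, and Luecke for knots of tunnel number greater than one. To our knowledge, the best bound valid for all hyperbolic knots has been $|q|\leq 8$, which comes from the theorem of Lackenby and Meyerhoff \cite{LM} (see \cite[Proposition 2.3]{IMc}).

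In this paper, we prove Conjecture \ref{conj} for every hyperbolic knot, with the possible exception of a single half-integral slope.

\begin{theorem}\label{thm:main1}
If $K\subset S^3$ is hyperbolic and $K(p/q)$ is Seifert fibered, then $|q|\leq 2$.
\end{theorem}

\begin{theorem}\label{thm:main2}
Suppose that $K\subset S^3$ is hyperbolic and that $K(p/2)$ is Seifert fibered, with $p$ odd. Then:
\begin{enumerate}[(a)]
\item $K$ has no other non-integral Seifert fibered surgery.
\item Neither $K\big(\frac{p-1}{2}\big)$ nor $K\big(\frac{p+1}{2}\big)$ is hyperbolic.
\item $K$ has a boundary slope of the form $\frac p2\pm\frac1{2m}$ with $m\geq 3$ odd.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main1} follows from a more general distance bound.

\begin{theorem}\label{thm:main3}
Let $M$ be the exterior of a hyperbolic knot in an integral homology sphere. If $M(\mu)$ is $S^3$ or a lens space, and $M(\alpha)$ is a small Seifert fibered space with finite first homology, then $\Delta(\mu,\alpha)\leq 2$.
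\end{theorem}

This bound is sharp. On the pretzel knot $P(-2,3,7)$, the slope $19$ gives a lens space and the slope $17$ gives a small Seifert fibered space \cite{BH}. We also obtain the complete list of knots that have a Seifert fibered surgery of denominator at least three.

\begin{corollary}\label{cor:all}
If $K\subset S^3$ is any knot and $K(p/q)$ is Seifert fibered with $|q|\geq 3$, then $K$ is a torus knot (possibly trivial) or a cable of a torus knot.
\end{corollary}

All three theorems come from one count on the $\SL(\C)$ character variety of $M$. First, we note that the irreducible characters of a small Seifert fibered space are real. Next, we orient the real arcs of the character variety by Reidemeister torsion, and show that these characters all contribute with the same sign to a certain intersection number. Finally, we compare this signed count with the count of complex characters given by Culler--Shalen theory. The comparison is an inequality which turns out to be an equality, and at distance three or more the equality forces characters near the discrete faithful one to be real.

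Several ingredients are due to others. The complex count is that of \cite{CGLS}, and it was applied to Seifert fibered fillings in \cite{BZ96,BZ98,BB}. Torsion as a volume form on a curve of characters was studied by Porti \cite{Porti} and Dubois \cite{Dubois}, and our computation for Seifert fibered spaces follows Freed \cite{Freed}. The passage between $\SU(2)$ and $\SL(\R)$ through the Euclidean group is due to Frohman and Klassen \cite{FK} and to Dunfield and Rasmussen \cite{DR}; Proposition \ref{prop:balance} is a local version of the main theorem of \cite{DR}. Our signed count is modeled on Sturm's theorem, which Gordon \cite{Gor17} used to count real representations of 2-bridge knots.

\begin{organization}
Section \ref{sec:prelim} fixes notation and collects background. Section \ref{sec:curve} selects the curves of characters that we use, Section \ref{sec:orient} orients their real points, and Section \ref{sec:count} carries out the count. Section \ref{sec:three} proves Theorems \ref{thm:main1} and \ref{thm:main3} and Corollary \ref{cor:all}, and Section \ref{sec:two} proves Theorem \ref{thm:main2}.
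\end{organization}

\subsection{A word on half-integral surgeries}

Each part of Theorem \ref{thm:main2} gives a class of knots for which the whole conjecture holds.

\begin{corollary}
Conjecture \ref{conj} holds for $K$ if $K$ is amphichiral, or if no two consecutive integers are exceptional slopes of $K$, or if no boundary slope of $K$ has odd denominator greater than one.
\end{corollary}

We do not rule out half-integral slopes in general. Our argument does not distinguish $S^3$ from a lens space, and for lens spaces the situation of Theorem \ref{thm:main2} does occur. Take $P(-2,3,7)$ with $\mu=19$ and $\alpha=17$. The two slopes at distance one from both, $18$ and $1/0$, are exceptional, and the boundary slope $16$ lies at distance one from $\alpha$ and distance three from $\mu$.

\subsection{Open questions}

What is left of Conjecture \ref{conj} is the following.

\begin{question}
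Is there a hyperbolic knot in $S^3$ with exceptional slopes $k$, $k+\frac12$, and $k+1$, for some $k\in\Z$, of which the middle one is Seifert fibered?
\end{question}

\section{Preliminaries}\label{sec:prelim}

\subsection{Dehn surgery}\label{subsec:setup}

We write $M(\beta)$ for the Dehn filling of $M$ along the slope $\beta$, and $\Delta$ for the distance between slopes. A Seifert fibered space is \emph{small} if it fibers over $S^2$ with at most three exceptional fibers. We do not count $S^2\times S^1$ as a lens space.

Except in the subsections that complete the proofs of the main theorems, we make the following assumptions.
\begin{itemize}
\item $M$ is the exterior of a hyperbolic knot in an integral homology sphere.
\item $M(\mu)$ is $S^3$ or a lens space.
\item $Y=M(\alpha)$ fibers over $S^2$ with exactly three exceptional fibers, and $H_1(Y)$ is finite.
\item $q=\Delta(\mu,\alpha)\geq 2$.
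\end{itemize}
Both fillings are irreducible, and neither contains a closed orientable incompressible surface (see \cite[Chapter VI]{Jaco}).

Let $L=H_1(\partial M)$, which we regard as a subgroup of $\pi_1(M)$. Orient $\mu$ and $\alpha$, and choose $\delta\in L$, so that $\{\mu,\delta\}$ is a basis and
\begin{equation}\label{eq:alpha}
\alpha=q\delta+j\mu,\qquad 1\leq j\leq q/2.
\end{equation}
Call a slope \emph{adjacent} if it is at distance one from both $\mu$ and $\alpha$. If $j\geq 2$, there are no adjacent slopes. If $j=1$ and $q\geq 3$, the only one is $\delta$. If $q=2$, they are $\delta$ and $\delta'=\delta+\mu$.

\subsection{Some exceptional Dehn surgery results}

\begin{theorem}[{\cite[Theorem 2.0.3]{CGLS}}]\label{thm:cgls}
If $\beta$ is a boundary slope of $M$, then one of the following holds: $M(\beta)$ is Haken; $M(\beta)$ is a connected sum of two lens spaces; $M$ contains a closed incompressible surface that stays incompressible in every filling at distance greater than one from $\beta$; or $M$ fibers over the circle with a planar fiber of slope $\beta$.
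\end{theorem}

It follows that neither $\mu$ nor $\alpha$ is a boundary slope. The next statement combines \cite[Theorem 1]{Wu92} with \cite[Theorem 2.4.3]{CGLS}.

\begin{theorem}\label{thm:wu}
Let $S\subset M$ be a closed, connected, orientable, incompressible surface of genus at least two. Suppose that $S$ compresses in two fillings at distance at least two. Then an incompressible annulus joins $S$ to $\partial M$, and its slope on $\partial M$ is at distance one from both filling slopes.
\end{theorem}

\subsection{Character varieties}\label{subsec:char}

We refer to \cite{CS} and \cite[Chapter 1]{CGLS} for the $\SL(\C)$ character variety $X(M)$. By a \emph{curve} we mean an irreducible one-dimensional subvariety $C\subset X(M)$ that contains an irreducible character. Its smooth projective model $\wC$ consists of \emph{finite} points, which lie over characters, and \emph{ideal} points. A character is \emph{nonabelian} if it is the character of some nonabelian representation. We use three standard facts.

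\begin{enumerate}[(C1)]
\item Suppose that a reducible character $\chi+\chi^{-1}$ is nonabelian or lies on a curve. Then $\chi^2$ sends a generator of $H_1(M)$ to a root of the Alexander polynomial \cite[Section 6]{CCGLS}. So there are finitely many such characters, and each has $\chi^2\neq 1$.
\item A discrete faithful character $x_0$ lies on a one-dimensional component of $X(M)$, on which the trace of every nontrivial element of $L$ is nonconstant \cite[Proposition 1.1.1]{CGLS}.
\item The character of an irreducible representation that is not central on $L$ lies on a component of positive dimension \cite[Proposition 3.2.1]{CS}.
\end{enumerate}

Fix a spine $Q$ of $M$ with one vertex. It gives a presentation
$$\pi_1(M)=\langle g_1,\dots,g_n\mid r_1,\dots,r_{n-1}\rangle.$$
After elementary expansions, we may assume that the generators include some generating set together with all products $g{g'}^{\pm1}$ of two of its members. If all of these have trace $\pm2$ under a representation, then its image consists of commuting unipotent matrices, up to sign. By (C1), at any character $x$ on a curve, some generator has trace other than $\pm2$.

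Suppose this generator is $g_1$. Every representation with character near $x$ is conjugate to one of the form
\begin{equation}\label{eq:normal}
g_1\mapsto\begin{pmatrix}u&0\\0&u^{-1}\end{pmatrix},\qquad
g_i\mapsto\begin{pmatrix}a_i&b_i\\c_i&d_i\end{pmatrix}\quad(i\geq 2),
\end{equation}
where $u\neq\pm1$ is a holomorphic function of the character. The diagonal entries of the image of any $g$ can be recovered from the traces of $g$ and $g_1g$. Hence $a_i$, $d_i$, and the products $b_ic_k$ are holomorphic functions of the character. The matrix $(b_ic_k)$ has rank one at irreducible characters and vanishes at reducible ones.

\begin{lemma}\label{lem:family}
Let $s$ be a local coordinate centered at a finite point of $\wC$. The nearby points are the characters of a holomorphic family $\rho_s$ of the form \eqref{eq:normal}, with $(c_i(0))\neq 0$. In particular, $\rho_0$ is nonabelian.
\end{lemma}

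\begin{proof}
A rank one matrix of holomorphic germs is the product of a column and a row, and the row can be taken to be nonzero at $s=0$. Apply this to $(b_ic_k)$. The relations $r_i=1$ hold for $s\neq0$, and therefore for $s=0$.
\end{proof}

For $\beta\in L$, let $t_\beta$ be the trace of $\beta$, and put $t=t_\mu$. Let $\rho$ be nonabelian. Since $\pi_1(M(\mu))$ is cyclic, $\rho(\mu)\neq\pm I$. So the matrix $\mu_0=\rho(\mu)-\frac t2I$ is nonzero, and there are numbers $U_\beta$ with
$$\rho(\beta)=\tfrac12t_\beta I+U_\beta\,\mu_0\qquad(\beta\in L).$$
Thus $U_\mu=1$, $U_{-\beta}=-U_\beta$, and $U_\beta=0$ if and only if $\rho(\beta)=\pm I$. Multiplying matrices gives
\begin{equation}\label{eq:add}
2U_{\beta+\beta'}=t_\beta U_{\beta'}+t_{\beta'}U_\beta,\qquad t_\beta^2-4=(t^2-4)U_\beta^2.
\end{equation}
For any $g\in\pi_1(M)$, we also have
$$2\tr\rho(\beta g)-t_\beta\tr\rho(g)=U_\beta\,\big(2\tr\rho(\mu g)-t\tr\rho(g)\big).$$
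If $\rho$ is irreducible, the last factor is nonzero for some $g$. If $\rho$ is reducible, it is nonzero for $g=\mu$. Indeed, $L$ maps onto $H_1(M)$, so (C1) gives a class $\beta$ with $t_\beta\neq\pm2$, and then $t\neq\pm2$ by \eqref{eq:add}.

So $U_\beta$ is a continuous function on the set of nonabelian characters, given locally by a ratio of trace polynomials with rational coefficients. By Lemma \ref{lem:family}, it is a meromorphic function on each $\wC$ with no pole at a finite point.

Call a point $x\in\wC$ \emph{unbounded} if some $t_\beta$ has a pole there, and \emph{bounded} otherwise. A bounded point may be finite or ideal. At an unbounded point, exactly one slope has finite trace, and it is a boundary slope \cite[Chapter 1]{CGLS}. Therefore $t$ and $t_\alpha$ have poles at $x$. The eigenvalues
$$\lambda_\beta=\tfrac12\big(t_\beta+U_\beta\sqrt{t^2-4}\big)$$
are meromorphic at $x$, and $v(\beta)=\ord_x\lambda_\beta$ defines a homomorphism $v\colon L\to\Z$. We choose the square root so that $v(\mu)>0$, and write
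$$m=v(\mu)\geq1,\qquad d=v(\delta),\qquad a=v(\alpha)=qd+jm\neq0.$$
The function $t_\beta$ has a pole of order $|v(\beta)|$. Since $U_\beta=(\lambda_\beta-\lambda_\beta^{-1})/(\lambda_\mu-\lambda_\mu^{-1})$,
\begin{equation}\label{eq:order}
\ord_xU_\beta\geq m-|v(\beta)|,
\end{equation}
with equality unless $\lambda_\beta(x)=\pm1$. Finally, if $v(\beta)=0$, then $\lambda_\beta(x)$ is a root of unity \cite[Section 5]{CCGLS}.

\subsection{Reidemeister torsion}\label{subsec:torsion}

All twisted coefficients are in $\g=\mathfrak{sl}_2(\C)$ with the adjoint action. We need two properties of torsion (see \cite{Milnor,Turaev}). First, it is multiplicative in short exact sequences of based complexes, up to the torsion of the long exact sequence and a sign that depends only on the dimensions of the cochain and cohomology groups. Second, the torsions of a closed manifold computed from two fixed cell structures, with ordered and oriented cells, differ by a sign that does not depend on the acyclic representation. We only use signs of real torsions, so it does not matter whether one works with the torsion or its inverse.

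The retraction $\partial M\to Q$ gives words representing $\mu$ and $\delta$, together with an identity
\begin{equation}\label{eq:word}
\delta\mu\delta^{-1}\mu^{-1}=\prod_k w_k\,r_{i_k}^{\,n_k}\,w_k^{-1},\qquad n_k=\pm1,
\end{equation}
in the free group on the $g_i$. For a representation $\rho$ and a cochain $\xi\in C^2(Q;\g)=\g^{n-1}$, put
\begin{equation}\label{eq:kappa}
\kappa(\xi)=\sum_kn_k\tr\big(\rho(w_k)\,\xi_{i_k}\,\rho(w_k)^{-1}\rho(\mu)\big).
\end{equation}
In other words, we evaluate $\xi$ on $\partial M$ and pair the result with $\mu_0$. So $\kappa$ vanishes on coboundaries.

If $\rho$ is nonabelian, then $\kappa\neq0$. To see this, note that $H^0(M;\g)=0$. By duality, $H^2(M;\g)$ maps onto $H^2(\partial M;\g)$, and pairing with $\mu_0\neq 0$ is nontrivial on the latter group.

Suppose also that $H^1(M;\g)$ is spanned by a single class $z\neq0$. Then $H^2(M;\g)$ is spanned by a class on which $\kappa=1$. Let $T(\rho,z)$ be the torsion of $C^*(Q;\g)$ with these two classes as a basis of cohomology. It is invariant under conjugation, and it is independent of the basis of $\g$ because $\chi(Q)=0$.

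\subsection{Seifert fibered spaces}

\begin{lemma}\label{lem:seifert}
Let $\rho$ be a nonabelian representation of $\pi_1(M)$ with $\rho(\alpha)=\pm I$. Then the character of $\rho$ is real, and $H^*(Y;\g)=0$. The torsion $\tor(Y,\rho)$ is real, and its sign does not depend on $\rho$.
\end{lemma}

\begin{proof}
Write $Y=(P\times S^1)\cup V_1\cup V_2\cup V_3$, where $P$ is a pair of pants and the $V_i$ are solid tori. Let $h$ be the fiber, $f_i$ the core of $V_i$, and $y_i$ the corresponding boundary curve of $P$, with $y_1y_2y_3=1$. We regard $\rho$ as a representation of $\pi_1(Y)$, defined up to sign.

Both $h$ and $y_i$ are powers of $f_i$. If $\rho(h)\neq\pm I$, then the image of $\rho$ lies in the centralizer of $\rho(h)$ in $\SL(\C)$, which is abelian. So $\rho(h)=\pm I$, and the $\rho(f_i)$ and $\rho(y_i)$ have finite order. None of them is $\pm I$, since any two of the $\rho(y_i)$ generate the image up to sign. The traces of $y_1$, $y_2$, and $y_1y_2$ are real, so all traces are real.

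Choose $v_i\neq 0$ in the line of $\g$ fixed by $f_i$. The twisted cohomology of each of $y_i$, $\partial V_i$, and $V_i$ is its ordinary cohomology tensored with $v_i$. We use fixed integral bases, tensored with $v_i$, for these groups, taking product bases on $\partial V_i=y_i\times S^1$.

Since $H^0(P;\g)=0$, the space $H^1(P;\g)$ has dimension three, and by duality it maps onto $H^1(\partial P;\g)\cong\C^3$. Give it the basis pulled back by this isomorphism, and give $H^*(P\times S^1;\g)$ the product basis. In these bases, the Mayer--Vietoris map
$$H^*(P\times S^1;\g)\oplus\bigoplus_iH^*(V_i;\g)\longrightarrow\bigoplus_iH^*(\partial V_i;\g)$$
is given by integer matrices that do not depend on $\rho$. It is an isomorphism, because the meridian of $V_i$ is not the fiber. Thus $H^*(Y;\g)=0$.

A product with $S^1$, with trivial holonomy along $S^1$ and product bases, has torsion $\pm1$, and the sign is determined by dimensions. This applies to $P\times S^1$ and to each $\partial V_i$. The torsion of $V_i$ is, up to inversion,
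$$\det\big(\Ad\rho(f_i)-1\ \big|\ \g/\C v_i\big)=4-\tr^2\rho(f_i)>0.$$
The last assertion now follows from multiplicativity.
\end{proof}

\section{Curves of characters}\label{sec:curve}

Let $B$ be the product of the functions $U_\beta$ over the adjacent slopes $\beta$, so that $B=1$ if there are none. Let $X$ be the union of those positive-dimensional components of $X(M)$ which contain an irreducible character with $B\neq0$. The set $X$ is invariant under complex conjugation, and it contains $x_0$ by (C2).

We allow $M$ to contain closed essential surfaces. The next two lemmas show that their effect is confined to the locus $B=0$.

\begin{lemma}\label{lem:bounded}
Let $x$ be a bounded ideal point of any curve. Then every $U_\beta$ is holomorphic at $x$, $B(x)=0$, and $U_\alpha(x)\neq0$.
\end{lemma}

\begin{lemma}\label{lem:X}
Every component of $X$ is a curve on which $t$ is nonconstant, and it contains a character with $U_\alpha=0$.
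\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:bounded}]
The point $x$ gives a representation of $\pi_1(M)$ over a discretely valued field, and so an action on a tree of lattices \cite{CS}. No vertex is fixed by the whole group. Since $x$ is bounded, $L$ fixes a vertex.

Say that a closed orientable surface $S\subset M$ is \emph{dual} to the action if the regions complementary to $S$ in the universal cover can be labeled equivariantly by vertices, so that neighboring regions have neighboring labels. Such a surface is obtained from an equivariant map to the tree that is constant on each boundary plane. Every dual surface is nonempty.

Choose a dual surface $S$ that minimizes the sum of the squares of the genera of its components, and then the number of components. Compressing a dual surface gives a dual surface. So does deleting an innermost sphere, or the boundary-parallel torus nearest to $\partial M$. Hence $S$ is incompressible, and its components have genus at least two.

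Each component compresses in $M(\mu)$ and in $Y$. By Theorem \ref{thm:wu}, an incompressible annulus $A$ runs from an adjacent slope $\beta$ on $\partial M$ to a component $S_1$ of $S$. After removing trivial circles of intersection and passing to a subannulus, we may assume that the interior of $A$ misses $S$. Lift $A$ so that it meets the boundary plane stabilized by $L$. Let $w$ label the region containing this lift, and let $w'$ label the region across the lift of $S_1$ on which it ends. Then $L$ fixes $w$, and $\beta$ fixes $w'$.

We claim that $\mu$ does not fix $w'$. Suppose it does, so that $L$ fixes $w'$. Let $N_0\cong T^2\times I$ be a regular neighborhood of $A\cup\partial M$ in $M$ cut along $S$. Form $S_1'$ from $S_1$ by replacing the annulus $S_1\cap N_0$ with the frontier of $N_0$. Relabeling the lifts of $N_0$ by the translates of $w'$ shows that $(S-S_1)\cup S_1'$ is dual. It has the same complexity as $S$, so $S_1'$ is incompressible.

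After a small isotopy, $S_1$ and $S_1'$ cut off a submanifold $N_1$ containing $\partial M$. Since $\Delta(\beta,\mu)=1$, the filling $N_1(\mu)$ is a product $S_1\times I$. The rest of $M(\mu)$ has incompressible boundary. Thus $S_1$ is incompressible in $M(\mu)$, and this contradiction proves the claim.

All the $t_\gamma$, for $\gamma\in L$, lie in the valuation ring. So $\gamma$ fixes the vertex of a lattice $\Lambda$ exactly when $U_\gamma\mu_0\Lambda\subset\Lambda$. As $\beta$ fixes $w'$ and $\mu$ does not, $\ord_xU_\beta>\ord_xU_\mu=0$. Hence $B(x)=0$. Since $\beta$ and $\mu$ generate $L$, formula \eqref{eq:add} shows that every $U_\gamma$ is holomorphic at $x$. Since $\alpha\equiv\pm\mu$ modulo $\beta$, it also gives $U_\alpha(x)=\pm1$.
\end{proof}

Suppose $U_\beta\not\equiv0$ on $\wC$, and let $n(\beta)$ be the number of its bounded zeros, counted with multiplicity. By Lemma \ref{lem:bounded} it has no bounded poles, so \eqref{eq:order} gives
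\begin{equation}\label{eq:degree}
0\leq n(\beta)\leq\sum_x\big(|v(\beta)|-m\big),\qquad n(\alpha)=\sum_x\big(|a|-m\big),
\end{equation}
where the sums run over the unbounded points. The formula for $n(\alpha)$ applies to every curve, because $U_\alpha\not\equiv0$ near any ideal point.

\begin{proof}[Proof of Lemma \ref{lem:X}]
Suppose that a component of $X$ has dimension at least two, or that $t$ is constant on it. Then it contains a curve on which $t$ is constant and $B\not\equiv0$. All ideal points of this curve are bounded. By Lemma \ref{lem:bounded}, $B$ is holomorphic on its projective model and has a zero, which is a contradiction.

Now suppose that $n(\alpha)=0$ on a component, so that $\sum|a|=\sum m>0$. If $U_\delta\equiv0$, then $a=jm$ at every unbounded point. This gives $j=1$ and $B\equiv0$, which is excluded. So \eqref{eq:degree} applies to $\delta$, and
$$q\sum m\leq q\sum|d|=\sum|a-jm|\leq(1+j)\sum m.$$
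By \eqref{eq:alpha}, this forces $q=2$, and $a<0$ at every unbounded point. But then
$$2\sum|v(\delta')|=\sum|a+m|<2\sum m,$$
which contradicts \eqref{eq:degree} for $\delta'$. So $U_\alpha$ has a bounded zero, and this is a finite point by Lemma \ref{lem:bounded}.
\end{proof}

\section{Orienting the real characters}\label{sec:orient}

Let $\wX$ be the disjoint union of the smooth projective models of the components of $X$. Complex conjugation acts on $\wX$, and its fixed set $\wX(\R)$ is a union of circles. The functions $t_\beta$ and $U_\beta$ are real on these circles. A \emph{half-branch} at $x\in\wX(\R)$ is one of the two germs of arcs of $\wX(\R)-\{x\}$ at $x$.

Call a finite point \emph{regular} if its character is irreducible and $\dim H^1(M;\g)=1$. At such a point $X(M)$ is smooth, with tangent line $H^1(M;\g)$ \cite{Weil}. We will see in Lemma \ref{lem:simple} that all but finitely many points are regular.

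A real regular point is the character of a representation $\rho$ into $\SU(2)$ or $\SL(\R)$. The complex $C^*(Q;\g)$ and the functional $\kappa$ are then defined over $\R$, so $T(\rho,z)$ is real when $z$ is tangent to $\wX(\R)$. We orient the real regular points by the condition $T(\rho,z)>0$. For a half-branch $\ell$ at any real point $x$, let $\eps(\ell)=1$ if $\ell$ is oriented away from $x$, and let $\eps(\ell)=-1$ otherwise. This orientation has two properties.

\begin{proposition}\label{prop:sign}
Every bounded zero of $U_\alpha$ on $\wX$ is real and simple. After reversing all the orientations at once if necessary, $\eps(\ell)$ equals the sign of $t_\alpha U_\alpha$ on $\ell$, for every half-branch $\ell$ at such a zero.
\end{proposition}

\begin{proposition}\label{prop:balance}
Let $x\in X$ be a real character with $B(x)\neq0$. Then $\sum\eps(\ell)=0$, where $\ell$ runs over the half-branches at all real points of $\wX$ lying over $x$.
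\end{proposition}

\subsection{The characters of the Seifert fibered filling}

Let $x$ be a bounded zero of $U_\alpha$. It is a finite point, so Lemma \ref{lem:family} provides a family $\rho_s$. Let $z_s\in H^1(M;\g)$ be the class of its derivative.

Choose $\gamma$ so that $\{\alpha,\gamma\}$ is a basis of $L$. Then $\rho_0(\gamma)\neq\pm I$. We obtain $Y$ from $M$ by adding a 2-cell and a 3-cell, and $C^*(Y,M;\g)$ is the complex
\begin{equation}\label{eq:relative}
\Ad\rho_0(\gamma)-1\colon\ \g\longrightarrow\g
\end{equation}
in degrees two and three. Its kernel is spanned by $\mu_0$, and its cokernel is spanned by any $\nu$ with $\tr(\nu\mu_0)=1$. By Lemma \ref{lem:seifert}, the connecting maps
\begin{equation}\label{eq:connecting}
H^1(M;\g)\to H^2(Y,M;\g),\qquad H^2(M;\g)\to H^3(Y,M;\g)
\end{equation}
are isomorphisms. The first is evaluation on $\alpha$. Since $t_\alpha'(0)=0$ by \eqref{eq:add}, it sends $z_0$ to $\big(2U_\alpha'(0)/t_\alpha(0)\big)\mu_0$. The second is evaluation on $\partial M$. It sends the class with $\kappa=1$ to $\pm\nu$, with a sign fixed by the orientations of the cells.

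\begin{lemma}\label{lem:simple}
The zero $x$ is simple and real. All but finitely many points of $\wX$ are regular.
\end{lemma}

\begin{proof}
By \eqref{eq:connecting}, $\dim H^1(M;\g)=1$ at $\rho_0$. The second assertion follows from semicontinuity and Lemma \ref{lem:X}.

The space of cocycles at $\rho_0$ has dimension four, and the conjugates of the $\rho_s$ form a four-dimensional set. So the representation variety is smooth of dimension four at $\rho_0$. Choose a complex disk $D$ in it transverse to the orbit of $\rho_0$. Conjugating $\rho_s$ into $D$ gives a holomorphic map that is injective near $s=0$, since the characters are distinct. This map is therefore a local isomorphism, and $z_0\neq0$. Hence $U_\alpha'(0)\neq0$.

Suppose another point of $\wX$ lies over the same character, with family $\rho_s'$. We claim that $\rho_0'$ is conjugate to $\rho_0$. This is clear if the character is irreducible. Otherwise, both are nonabelian and lower triangular, with the same diagonal. By the proof of Lemma \ref{lem:seifert}, both are determined by their projective restrictions to the rank two free group $\pi_1(P)$. The first cohomology of this group with coefficients in a nontrivial rank one module is one-dimensional, and the claim follows.

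Both points therefore parametrize the characters of $D$, so they coincide. Thus $x$ is the only point over its character. That character is real by Lemma \ref{lem:seifert}, so $x$ is real.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sign}]
The torsion of \eqref{eq:relative}, with bases $\mu_0$ and $\nu$, is the determinant of a map that sends $\mu_0$ to $\nu$ and agrees with \eqref{eq:relative} on a complement of $\mu_0$. When $\mu_0$ is diagonalizable, we may take $\nu=\mu_0/\tr(\mu_0^2)$, and the determinant is
$$\frac{4-t_\gamma^2}{\tr(\mu_0^2)}=-2U_\gamma^2.$$
This is an identity about a pair of commuting noncentral matrices, so by continuity the value is $-2U_\gamma^2$ when $\mu_0$ is nilpotent as well.

By multiplicativity, $\tor(Y,\rho_0)$ is the product of the three numbers
$$T(\rho_0,z_0),\qquad 2U_\alpha'(0)/t_\alpha(0),\qquad 2U_\gamma(0)^2,$$
each raised to the power $\pm1$, and a sign independent of $x$.

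Take $s$ to be real on $\wX(\R)$. The function $T(\rho_s,z_s)$ is continuous and nonzero near $s=0$. It is real for real $s\neq0$, and hence at $s=0$. Also $U_\gamma(0)^2>0$. Lemma \ref{lem:seifert} now shows that the sign of $T(\rho_0,z_0)\,t_\alpha(0)\,U_\alpha'(0)$ is independent of $x$. So $t_\alpha U_\alpha$ either increases in the positive direction at every such $x$, or decreases at every such $x$.
\end{proof}

From now on, the orientation is normalized as in Proposition \ref{prop:sign}.

\subsection{Singular and reducible characters}

We use the following standard principle. Let $F$ be a section of an oriented bundle of rank $k-1$ over an oriented $k$-manifold. Suppose that a compact part $Z_0$ of the zero set has a compact neighborhood in the zero set consisting of $Z_0$ and finitely many half-open arcs, along which $F$ is transverse to zero. Then as many of these arcs are oriented toward $Z_0$ as away from it. Indeed, a perturbation of $F$ near $Z_0$ turns the neighborhood into a compact oriented 1-manifold bounded by the far ends of the arcs.

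\begin{proof}[Proof of Proposition \ref{prop:balance}]
Choose a small compact neighborhood $N$ of $x$ in the set of real characters. By (C1) and the continuity of $B$, we may assume that the nonabelian characters in $N-\{x\}$ are regular points of $X$ and make up exactly the half-branches in question. We use the normal form \eqref{eq:normal}. Renumbering the generators changes $T$ by a fixed sign, which does not affect the statement.

\smallskip
\noindent\emph{The equations.} For a tuple of matrices $A=(A_1,\dots,A_n)$ close to a representation, put $F(A)=(\log r_i(A))_i\in\g^{n-1}$. At a representation, $dF$ is the coboundary $C^1(Q;\g)\to C^2(Q;\g)$. One of the equations $F=0$ is redundant. To remove it, define
$$\Phi(A,\xi)=\tr\Big(\prod_k w_k(A)\exp(n_k\xi_{i_k})\,w_k(A)^{-1}\cdot\mu(A)\Big)-\tr\mu(A).$$
Then $\Phi(A,0)=0$, and $\Phi(A,F(A))=0$ by \eqref{eq:word}. So the linear functional
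$$\kappa_A=\int_0^1\partial_\xi\Phi(A,sF(A))\,ds$$
annihilates $F(A)$. It is equivariant under conjugation, and at a representation it equals $\kappa$. Thus, near the nonabelian representations, $F$ is a section of the bundle $\ker\kappa_A$.

Let $G$ be $\SU(2)$, $\SU(1,1)$, or $\SL(\R)$. An orientation of its Lie algebra orients the bundle $\ker\kappa_A$, which has real rank $3n-4$. It also orients any slice for the conjugation action on $G^n$, which has dimension $3n-3$. At a regular point, $F$ is transverse to zero. By the definition of torsion, the induced orientation of the zero set is the one given by $T$, up to a universal sign.

Since $u+u^{-1}$ is real, there are two cases.

\smallskip
\noindent\emph{Case (1): $u$ is real.} On $N$, the functions $a_i$, $d_i$, and $b_ic_k$ are real. Let $V\subset\SL(\R)^n$ consist of the tuples \eqref{eq:normal} with $u$ near $u(x)$ and $\sum c_i^2=1$. This is a slice consisting of nonabelian tuples. The zeros of $F$ in $V$ with character in $N$ form a compact set, because $b_i=\sum_k(b_ic_k)c_k$. Each half-branch is covered by exactly two arcs, exchanged by $(b,c)\mapsto(-b,-c)$. Applying the principle, with $Z_0$ the set of zeros over $x$, gives $2\sum\eps(\ell)=0$.

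\smallskip
\noindent\emph{Case (2): $|u|=1$.} Reality of the traces of $g$ and $g_1g$ implies that the two diagonal entries of the image of any $g$ are complex conjugates. So on $N$ we have $d_i=\bar a_i$, and the matrix $(b_ic_k)$ is Hermitian of rank at most one. For $\tau\in\R$, let
$$G_\tau=\left\{\begin{pmatrix}a&\tau\bar c\\c&\bar a\end{pmatrix}:\ |a|^2-\tau|c|^2=1\right\}.$$
This is a smooth family of subgroups of $\SL(\C)$, with $G_{-1}=\SU(2)$ and $G_1=\SU(1,1)$. We write elements of its Lie algebra as
$$\xi(\theta,\eta)=\begin{pmatrix}i\theta&\tau\bar\eta\\ \eta&-i\theta\end{pmatrix},\qquad(\theta,\eta)\in\R\times\C,$$
and orient $G_\tau$ by these coordinates.

Let $V$ be the manifold of pairs $(\tau,A)$, where $A\in G_\tau^n$ has the form \eqref{eq:normal} with $u$ near $u(x)$ and $\sum|c_i|^2=1$. Diagonal conjugation gives a free circle action on $V$. The zeros of $F$ in $V/S^1$ with character in $N$ form a compact set, and each half-branch is covered exactly once. Let $Z_0$ be the set of zeros over $x$.

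Where $\pm\tau>0$, conjugation by a real diagonal matrix identifies $V$ with an open set of tuples in $G_{\pm1}^n$ whose first entry is diagonal. On lower left entries, this identification is
\begin{equation}\label{eq:rescale}
(\tau,c)\longmapsto|\tau|^{1/2}c.
\end{equation}
If $x$ is irreducible, then $\tau\neq0$ on $Z_0$, and the principle applies directly. So assume that $x$ is reducible. Then $Z_0\subset\{\tau=0\}$, and we must extend the construction across $\tau=0$.

Write $F=\xi(F_0,F_1)$, with $F_0\in\R^{n-1}$ and $F_1\in\C^{n-1}$. When $\tau=0$, the entry $a$ is a homomorphism $G_0\to S^1$. So the derivative of $F_0$ with respect to the arguments of the diagonal entries is the coboundary $C^1(Q;\R)\to C^2(Q;\R)$. This is onto, since $H^2(M;\R)=0$. Near $Z_0$, therefore, $V'=\{F_0=0\}$ is an oriented submanifold of $V$ on which $\tau$ is a submersion.

For the same reason, $\Phi(A,\xi(0,\eta))$ vanishes when $\tau=0$. Dividing it by $\tau$ and integrating as before, we obtain a smooth equivariant family of real linear functionals $\kappa'$ on $\C^{n-1}$. On $V'$ they satisfy
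$$\kappa_A(\xi(0,\eta))=\tau\kappa'(\eta).$$
Hence $\kappa'(F_1)=0$ on $V'$ where $\tau\neq0$, and so on all of $V'$.

We check that $\kappa'\neq0$ on $Z_0$. Formula \eqref{eq:kappa} defines a complex linear functional $\kappa=\partial_\xi\Phi(A,0)$ for any tuple $A$. Let $E_{12}$ and $E_{21}$ be the elementary matrices. For $\tau\neq0$, the functional $\kappa$ is real on the Lie algebra of $G_\tau$, and the conjugation of $\g$ fixing this Lie algebra exchanges $\eta E_{21}$ with $\tau\bar\eta E_{12}$. Therefore
$$\kappa(\xi(0,\eta))=2\tau\operatorname{Re}\kappa(\bar\eta E_{12}).$$
Letting $\tau\to0$ gives $\kappa'(\eta)=2\operatorname{Re}\kappa(\bar\eta E_{12})$ on $Z_0$.

A point of $Z_0$ is a nonabelian lower triangular representation, so $\kappa\neq0$ there. On a lower triangular cochain, $\kappa$ is a multiple of the value of the diagonal part on the untwisted cycle $\sum n_kr_{i_k}\in C_2(Q;\Z)$. This cycle is zero, since $H_2(Q)=0$. So $\kappa$ is nonzero on upper right entries, and $\kappa'\neq0$.

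We can now apply the principle to $F_1$, as a section of $\ker\kappa'$ over $V'/S^1$. It remains to compare the resulting orientation with the one given by $T$ on the two sides of $\tau=0$. Up to fixed signs, three factors enter:
\begin{itemize}
\item The Jacobian of \eqref{eq:rescale} has sign $\sgn\tau$.
\item Replacing $\kappa$ by $\kappa'$ changes the orientation of the bundle by $\sgn\tau$.
\item The orbit directions used to make $A_1$ diagonal contribute $|u^2-1|^2>0$.
\end{itemize}
The two factors $\sgn\tau$ cancel. So the two orientations differ by the same sign on both sides, and $\sum\eps(\ell)=0$.
\end{proof}

\section{Counting real characters}\label{sec:count}

Let $\ell$ be a half-branch at $x$, and let $\beta\in L$. If $x$ is unbounded, or if $x$ is bounded and $U_\beta(x)=0$, let $e_\beta(\ell)\in\{0,\pm1\}$ be the sign of $t_\beta U_\beta$ on $\ell$. Otherwise, let $e_\beta(\ell)=0$. Say that $x\in\wX$ is \emph{$\beta$-positive} if it is real and $\eps(\ell)e_\beta(\ell)=1$ on both of its half-branches. Proposition \ref{prop:sign} says that the bounded zeros of $U_\alpha$ are $\alpha$-positive.

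At an unbounded real point, we have $t_\beta U_\beta=(\lambda_\beta^2-\lambda_\beta^{-2})/(\lambda_\mu-\lambda_\mu^{-1})$, and the $\lambda_\beta$ are real on $\ell$. Consequently,
\begin{equation}\label{eq:esign}
e_\beta(\ell)=e_\mu(\ell)\sgn v(\beta)\qquad\text{whenever }v(\beta)\neq0.
\end{equation}

Let $\wX_1$ be the union of the components of $\wX$ on which $U_\delta\not\equiv0$. It includes the component through $x_0$. The goal of this section is the following.

\begin{proposition}\label{prop:count}
\leavevmode
\begin{enumerate}[(a)]
\item Every bounded zero of $U_\delta$ on $\wX_1$ is simple and $\delta$-positive.
\item At every unbounded point of $\wX_1$, the order of $U_\delta$ is exactly $m-|d|$.
\item If $q\geq3$, every unbounded point of $\wX_1$ is $\delta$-positive and has $m=1$.
\item If $q=2$, every unbounded point with $a>0$ is $\delta$-positive and has $m=1$ or $a=1$.
\end{enumerate}
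\end{proposition}

We prove this using an analog of the number of sign changes in a Sturm sequence. For $\beta,\beta'\in L$, define a function on $\wX(\R)$ by
$$\sigma(\beta,\beta')=\sgn\big(U_\beta\,U_{\beta'}\,U_{\beta+\beta'}\big)$$
at bounded points, and by $\sigma(\beta,\beta')=0$ at unbounded points. Following a path in $L$ from $\mu$ to $\alpha$, put
$$\Psi=\sum_{i=1}^{j-1}\sigma(i\mu,\mu)+\sum_{i=0}^{q-1}\sigma(j\mu+i\delta,\delta).$$
These functions are constant on each half-branch.

\begin{lemma}\label{lem:jump}
For every half-branch $\ell$ at a point $x$,
$$\Psi(\ell)-\Psi(x)=j\,e_\mu(\ell)+q\,e_\delta(\ell)-e_\alpha(\ell).$$
If $x$ is bounded and $B(x)=0$, then $\Psi(x)=0$.
\end{lemma}

\begin{proof}
The formula follows by telescoping, once we show that $\sigma=\sigma(\beta,\beta')$ satisfies
$$\sigma(\ell)-\sigma(x)=e_\beta+e_{\beta'}-e_{\beta+\beta'}.$$
Suppose first that $x$ is bounded. If none of $U_\beta$, $U_{\beta'}$, $U_{\beta+\beta'}$ vanishes at $x$, both sides are zero. If only $U_\beta$ vanishes, then $U_{\beta'}U_{\beta+\beta'}$ has the sign of $t_\beta$ at $x$, by \eqref{eq:add}, and so $\sigma(\ell)=e_\beta$. The case of $U_{\beta'}$ is the same. If only $U_{\beta+\beta'}$ vanishes, apply \eqref{eq:add} to $\beta'=(\beta+\beta')-\beta$. This shows that $U_\beta U_{\beta'}$ has the sign of $-t_{\beta+\beta'}$, and so $\sigma(\ell)=-e_{\beta+\beta'}$.

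In the remaining cases, either all three functions vanish at $x$, or $x$ is unbounded. In both cases $t_{\beta+\beta'}$ has the sign of $t_\beta t_{\beta'}$ on $\ell$, so $\sigma(\ell)=e_\beta e_{\beta'}e_{\beta+\beta'}$. By \eqref{eq:add}, $t_{\beta+\beta'}U_{\beta+\beta'}$ is a combination of $t_\beta U_\beta$ and $t_{\beta'}U_{\beta'}$ with positive coefficients. If $s_1,s_2$ are the signs of two real numbers and $s_3$ is the sign of such a combination, then $s_1s_2s_3=s_1+s_2-s_3$. This proves the formula.

If $B(x)=0$, then $j=1$, and every term of $\Psi$ contains the factor $U_\delta$. When $q=2$, both terms also contain $U_{\delta'}$. So $\Psi(x)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
Cut $\wX(\R)$ at finitely many points into open arcs of regular points on which $\Psi$ is constant. We include the isolated zeros of $U_\alpha$ and $U_\delta$ among the cut points. Each arc has one outgoing and one incoming end, so
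$$\sum_\ell\eps(\ell)\Psi(\ell)=0,$$
where $\ell$ runs over the half-branches at the cut points.

Apply Lemma \ref{lem:jump} at the bounded cut points, where $e_\mu=0$. The terms $\eps(\ell)\Psi(x)$ add up to zero. Indeed, if $B(x)=0$, then $\Psi(x)=0$. If $B(x)\neq0$, then $x$ is finite by Lemma \ref{lem:bounded}, the value $\Psi(x)$ depends only on the character, and Proposition \ref{prop:balance} applies. By Proposition \ref{prop:sign}, the terms $\eps e_\alpha$ add up to $2n(\alpha)$, with zeros counted on all of $\wX$. We obtain
\begin{equation}\label{eq:signed}
n(\alpha)=\frac q2\sum_{\text{bounded}}\eps(\ell)e_\delta(\ell)+\frac12\sum_{\text{unbounded}}\eps(\ell)\Psi(\ell).
\end{equation}
Off $\wX_1$ we have $e_\delta=0$. Counting zeros and unbounded points on $\wX_1$, formula \eqref{eq:degree} gives
\begin{equation}\label{eq:upper}
\frac12\sum_{\text{bounded}}\eps(\ell)e_\delta(\ell)\ \leq\ n(\delta)\ \leq\ \sum_{x\in\wX_1}\big(|d|-m\big).
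\end{equation}
Substituting this, and $n(\alpha)=\sum(|a|-m)$, into \eqref{eq:signed}, we find
\begin{equation}\label{eq:key}
\sum_{x\text{ unbounded}}c(x)\ \leq\ \frac12\sum_{\text{unbounded}}\eps(\ell)\Psi(\ell),
\end{equation}
where $c(x)=|a|-q|d|+(q-1)m$ on $\wX_1$, and $c(x)=|a|-m$ elsewhere.

We now compare the two sides of \eqref{eq:key} one point at a time. In the table below, the second column comes from $a=qd+jm$. The third comes from \eqref{eq:esign} and the formula $\Psi(\ell)=je_\mu+qe_\delta-e_\alpha$.

$$\begin{array}{|l||c|c|}
\hline
& c(x) & \text{upper bound for }|\Psi(\ell)|\\
\hline\hline
x\in\wX_1,\ d\geq0 & (q+j-1)m & q+j-1\\
\hline
x\in\wX_1,\ d<0<a & 2a+(q-j-1)m & 2+(q-j-1)\\
\hline
x\in\wX_1,\ a<0 & (q-j-1)m & q-j-1\\
\hline
x\notin\wX_1 & (j-1)m & j-1\\
\hline
\end{array}$$

Since $q-j-1\geq0$, we have $c(x)\geq|\Psi(\ell)|$ in every row. A real point has two half-branches, and a nonreal point has none. So the reverse of \eqref{eq:key} holds at each point. It follows that \eqref{eq:key} is an equality at each point, and that both inequalities in \eqref{eq:upper} are equalities. The latter gives (a) and (b).

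Let $x\in\wX_1$ be unbounded with $c(x)>0$. Then $x$ is real, and $\eps(\ell)\Psi(\ell)=c(x)$ on both half-branches. Because $|je_\mu-e_\alpha|\leq j+1\leq q$, the nonzero number $\Psi(\ell)$ has sign $e_\delta(\ell)$. So $x$ is $\delta$-positive.

If $q\geq3$, then $q-j-1>0$. Hence $c(x)>0$ in the first three rows, and equality forces $m=1$ in each. This is (c). If $q=2$ and $a>0$, then $x$ is in one of the first two rows, and $c(x)$ is $2m$ or $2a$ respectively. In both rows the bound is $2$, which gives (d).
\end{proof}

When $q=2$, we have $\wX_1=\wX$, and we can also write $\alpha=2\delta'+(-\mu)$. Keeping the functions $U_\beta$ and the orientation fixed, we may repeat the proof with $(-\mu,\delta')$ in place of $(\mu,\delta)$. This replaces $v$ by $-v$ and gives the following.

\begin{corollary}\label{cor:prime}
Suppose $q=2$. Every bounded zero of $U_{\delta'}$ on $\wX$ is simple and $\delta'$-positive. At every unbounded point, the order of $U_{\delta'}$ is $m-|v(\delta')|$. Every unbounded point with $a<0$ is $\delta'$-positive and has $m=1$ or $a=-1$.
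\end{corollary}

\section{The case of $q\geq3$}\label{sec:three}

We now bring in the discrete faithful character. The next lemma holds for all $q\geq2$.

\begin{lemma}\label{lem:hyp}
Some unbounded point of $\wX_1$ either has $m>1$ or is not $\delta$-positive.
\end{lemma}

\begin{proof}
Suppose not. Call a point of $\wX_1$ \emph{special} if it is unbounded or is a bounded zero of $U_\delta$. By Proposition \ref{prop:count}(a), all special points are $\delta$-positive. By parts (a) and (b), their number is
$$D=\sum(|d|-1)+\sum1=\sum|d|,$$
where the sums run over the unbounded points of $\wX_1$. This is also the number of poles of $t_\delta$ on $\wX_1$, counted with multiplicity.

Form a directed graph from the oriented arcs of $\wX_1(\R)$ as follows. Cut each special point into two endpoints, and identify finite points with $B\neq0$ that lie over the same character. Every vertex other than an endpoint has as many incoming as outgoing edges. If $B\neq0$ there, this is Proposition \ref{prop:balance}, since $U_\delta\neq0$ ensures that all points over the character lie in $\wX_1$. If $B=0$, then $q=2$ and the vertex is a zero of $U_{\delta'}$. By Corollary \ref{cor:prime} this zero is simple and $\delta'$-positive, so it has one incoming and one outgoing edge.

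Hence $D$ of the $2D$ endpoints are sources, and there are $D$ edge-disjoint directed paths from sources to sinks. On the interior of such a path, $t_\delta$ and $U_\delta$ are continuous, and $U_\delta$ does not vanish. By $\delta$-positivity, $t_\delta U_\delta$ is positive near the start and negative near the finish. So $t_\delta$ has opposite signs at the two ends. At each end, $|t_\delta|$ tends to a limit in $[2,\infty]$. Thus $t_\delta$ takes every value in $(-2,2)$ along each path.

It follows that, for all but finitely many $c\in(-2,2)$, all $D$ solutions of $t_\delta=c$ on $\wX_1$ are real. On the other hand, $x_0$ is not real, since a Kleinian group of finite covolume is not conjugate into $\SU(2)$ or $\SL(\R)$. We have $t_\delta(x_0)=\pm2$, and $t_\delta$ is nonconstant near $x_0$ by (C2). By the open mapping theorem, $t_\delta$ takes every value close to $t_\delta(x_0)$ at a nonreal point. This is a contradiction.
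\end{proof}

\subsection{Completing the proofs of Theorems \ref{thm:main1} and \ref{thm:main3}}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
If $M(\alpha)$ has at most two exceptional fibers, then its fundamental group is cyclic, and $\Delta(\mu,\alpha)\leq1$ by the Cyclic Surgery Theorem \cite{CGLS}. Otherwise, if $\Delta(\mu,\alpha)\geq3$, the assumptions of Subsection \ref{subsec:setup} hold, and Proposition \ref{prop:count}(c) contradicts Lemma \ref{lem:hyp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Suppose $|q|\geq2$. Then $H_1(K(p/q))$ is finite cyclic, so the Seifert fibered space $K(p/q)$ is irreducible. It is not Haken, because Haken Seifert fibered surgeries on $K$ are integral (\cite[Corollary J]{BZ94}; see also \cite{BZ98}). It is therefore small, and Theorem \ref{thm:main3} applies with $\mu$ the meridian.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
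Take $q\geq3$. If $K$ is neither a torus knot nor a cable of one, then \cite[Lemma 2.1]{IMc} gives a hyperbolic knot $K'$ with $K(p/q)\cong K'(p/q')$ for some $q'\geq q$. This contradicts Theorem \ref{thm:main1}.
\end{proof}

\section{The case of $q=2$}\label{sec:two}

We return to the assumptions of Subsection \ref{subsec:setup}, now with $q=2$. Theorem \ref{thm:main2} will follow from two lemmas.

\begin{lemma}\label{lem:ideal}
Every unbounded point of $\wX$ has $m=1$ or $|a|=1$. At least one has $|a|=1$ and $m\geq3$ odd.
\end{lemma}

\begin{lemma}\label{lem:neighbors}
Neither $M(\delta)$ nor $M(\delta')$ is hyperbolic.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:ideal}]
The first assertion is contained in Proposition \ref{prop:count}(d) and Corollary \ref{cor:prime}. Since $a=2d+m$, it suffices for the second to find a point with $m>1$. Suppose that $m=1$ at every unbounded point. The points with $a>0$ are $\delta$-positive.

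Let $x$ be a point with $a<0$. It is $\delta'$-positive, and $v(\delta')=(a+1)/2\leq0$. If $v(\delta')=0$, then $\lambda_{\delta'}(x)$ is a real root of unity. In that case \eqref{eq:order} is strict for $\delta'$, contrary to Corollary \ref{cor:prime}. So $v(\delta)<v(\delta')<0$, and \eqref{eq:esign} gives $e_\delta=e_{\delta'}$ on both half-branches. Thus $x$ is $\delta$-positive as well, which contradicts Lemma \ref{lem:hyp}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:neighbors}]
Suppose $M(\delta)$ is hyperbolic. A lift of its holonomy to $\SL(\C)$ gives a nonreal irreducible character $x$ of $\pi_1(M)$, with $U_\delta(x)=0$ and $U_{\delta'}(x)=1$. By (C3), $x$ lies on a component of $X(M)$ of positive dimension. On this component $U_\delta\not\equiv0$, since $x$ is isolated among the characters of $\pi_1(M(\delta))$ by local rigidity. So $B\not\equiv0$, and the component belongs to $X$. Any point over $x$ is then a nonreal bounded zero of $U_\delta$, which contradicts Proposition \ref{prop:count}(a). The argument for $\delta'$ is the same, using Corollary \ref{cor:prime}.
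\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:main2}}

Let $M$ be the exterior of $K$, let $\mu$ be the meridian, and let $\alpha=p/2$. As in the proof of Theorem \ref{thm:main1}, $M(\alpha)$ is small. It has three exceptional fibers by the Cyclic Surgery Theorem, so the assumptions of Subsection \ref{subsec:setup} hold. The adjacent slopes are $(p\pm1)/2$, and so (b) is Lemma \ref{lem:neighbors}.

Let $x$ be a point given by Lemma \ref{lem:ideal}, with $|v(\alpha)|=1$ and $v(\mu)=m\geq3$ odd. Then $v$ is onto. Its kernel is therefore generated by a boundary slope at distance $1$ from $p/2$ and distance $m$ from $1/0$. Such a slope equals $\frac p2\pm\frac1{2m}$, which proves (c).

Finally, let $\alpha'$ be any non-integral Seifert fibered slope of $K$. By Theorem \ref{thm:main1}, we may write $\alpha'=\alpha+2k\mu$ for some $k\in\Z$. No integral slope lies in the kernel of $v$, so no integral slope $\beta$ has $U_\beta\equiv0$ on the curve through $x$. This curve therefore also belongs to the set $X$ constructed from $\alpha'$. Applying Lemma \ref{lem:ideal} to $\alpha'$ gives $|v(\alpha')|=1$. Then
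$$2|k|m=|v(\alpha')-v(\alpha)|\leq2,$$
so $k=0$. This proves (a). \qed

\end{document}
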